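\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cy}{\mathcal C}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\nH}{\nabla_{\!H}}
\newcommand{\dpar}{d_{\mathrm{par}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[H\"older gradient estimates for orthotropic diffusion]{H\"older gradient estimates for orthotropic nonlinear diffusion equations in the Heisenberg group and in Carnot groups}
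\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak solutions of the parabolic orthotropic $p$-Laplace equation in the Heisenberg group $\Hn$ have a locally H\"older continuous horizontal gradient, in space and time, for every $p\geq2$. The theorem holds in Carnot groups of any step, for any splitting of the horizontal directions into blocks and, for locally bounded solutions, with a different exponent $p_i\geq2$ in each block.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In this paper we prove the continuity of the gradient for the degenerate parabolic equation studied by Circelli in \cite{Ci}. Given $T>0$ and an open subset $\Omega$ of the Heisenberg group $\Hn$, with horizontal frame $X_1,\ldots,X_{2n}$, the equation is
\begin{equation}\label{heis}
\p_tu=\sum_{i=1}^n\dv_i\big(|\nabla_iu|^{p-2}\nabla_iu\big)\quad\text{in } Q:=\Omega\times(0,T),
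\end{equation}
where $\nabla_iu=(X_iu,X_{i+n}u)$ and $\dv_i$ is the corresponding divergence. It is shown in \cite{Ci} that the horizontal gradient $\nH u$ is locally bounded when $2\leq p\leq4$. Since ellipticity is lost as soon as one of the blocks $\nabla_iu$ vanishes, it is also suggested there that H\"older continuity of $\nH u$ should not be expected. We show that it does hold, and for every $p\geq2$.

We work in a more general setting. Let $\G$ be a connected, simply connected nilpotent Lie group of step at most $s$, and let $X_1,\ldots,X_m$ be left-invariant vector fields that generate its Lie algebra. The main example is a basis of the first layer of a Carnot group, but the fields need not be linearly independent. We divide them into $n$ blocks in an arbitrary way, and denote by $\nabla_i$ and $\dv_i$ the gradient and the divergence along the $i$-th block. Given $p_1,\ldots,p_n\geq2$, we set $P=\max_ip_i$ and consider
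\begin{equation}\label{maineq}
\p_tu=\sum_{i=1}^n\dv_i\big(|\nabla_iu|^{p_i-2}\nabla_iu\big)\quad\text{in }Q=\Omega\times(0,T),\quad\Omega\subset\G.
\end{equation}
If $d$ is the Carnot--Carath\'eodory distance and $z=(x,t)$, $z'=(x',t')$, we write
\[
Q_r(z)=B(x,r)\times(t-r^2,t],\qquad \dpar(z,z')=d(x,x')+|t-t'|^{1/2}.
\]

\begin{mainthm}
Let $p_1,\ldots,p_n\geq2$ and let $u$ be a locally bounded weak solution of \eqref{maineq}. Then $\nH u=(X_1u,\ldots,X_mu)$ is locally H\"older continuous in $Q$.

More precisely, there are $\alpha\in(0,1)$ and $c\geq1$, depending only on $m,s,p_1,\ldots,p_n$, such that if $Q_{4r}(z_0)\Subset Q$ and $M:=1+r^{-1}\osc_{Q_{4r}(z_0)}u$, then
\begin{equation}\label{mainlip}
\max_i\sup_{Q_{2r}(z_0)}|\nabla_iu|^{p_i}\leq cM^P
\end{equation}
and
\begin{equation}\label{mainhol}
|\nH u(z)-\nH u(z')|\leq cM^P\Big(\frac{\dpar(z,z')}{r}\Big)^\alpha\quad\text{for all }z,z'\in Q_r(z_0).
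\end{equation}

If all the $p_i$ are equal to $p$, it is enough to assume $u\in L^p_{loc}(Q)$ instead of local boundedness. In particular, the conclusion holds for every weak solution $u\in L^p((0,T),HW^{1,p}(\Omega))$ of \eqref{heis}, for every $p\geq2$.
\end{mainthm}

Stationary solutions are included. For $n\geq2$, the function $|x_1|^{p/(p-1)}-|x_2|^{p/(p-1)}$ solves \eqref{heis}, so $\alpha$ cannot exceed $1/(p-1)$. When the exponents differ, boundedness has to be assumed, by the example in \cite{Gia}. Our exponent $\alpha$ comes from a compactness argument and is not explicit. We make no claim for exponents below $2$.

Equation \eqref{maineq} combines two difficulties, and the earlier continuity results that we know of treat them separately. The first is the lack of commutativity. For the stationary $p$-Laplacian, which is the case of a single block, H\"older continuity of the gradient was proved in $\Hn$ by Zhong \cite{Zh} and by Mukherjee and Zhong \cite{MZ}, and for H\"ormander vector fields of step two by Citti and Mukherjee \cite{CM}. In higher step, Capogna \cite{Cap} treated equations with quadratic growth. For the parabolic $p$-Laplacian in $\Hn$, the non-degenerate case was studied in \cite{CCG}, and Lipschitz bounds for $2\leq p\leq4$ were obtained in \cite{CCZ}.

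The second difficulty is the orthotropic degeneracy. In the Euclidean space, gradient bounds are proved in \cite{BBLV1,BB2} for the elliptic equation and in \cite{BBLV2} for the parabolic one. Continuity of the gradient in the plane is due to Bousquet and Brasco \cite{BB1}; see \cite{LR} for a modulus of continuity and the recent preprints \cite{Ka,Pl} for H\"older estimates, again in the plane. When both difficulties are present, the closest results are the gradient bounds of \cite{CCC}, for stationary solutions of \eqref{heis} with $p\geq2$, and those of \cite{Ci}. The Main Theorem gives H\"older continuity in the presence of both, with no restriction on the step, the dimension or the blocks.

\bigskip

We never differentiate the equation along non-commuting fields, so the terms that force $p\leq4$ in \cite{CCZ,Ci} do not appear. The starting point is Lemma \ref{propagation}: every value taken by the difference of two Lipschitz solutions is almost reached, or exceeded, on a whole ball nearby. Applied to $u$ and to a left translate of $u$, this compares an increment of $u$ with one that is twice as long, up to an error that is summable over the scales. It follows that increments along commutators are of order higher than one, and that $\nH u$ is almost constant wherever $u$ is almost affine.

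The first of these facts reduces a Liouville theorem for \eqref{maineq} to the Euclidean space. There we touch the range of the gradient with a level set of a convex function that has corners along the degenerate set. The corners make the solution, minus an affine function, monotone in a cone of directions. This monotonicity replaces the missing ellipticity in De Giorgi's argument. By compactness, the Liouville theorem yields a decay of the oscillation of $\nH u$, which we iterate in cylinders where each block has its own length scale. Such rescalings are not automorphisms of $\Hn$, but they are automorphisms of a free nilpotent group, to which the equation can be lifted.

Several of these tools have classical origins. Lifting goes back to \cite{RS}, and difference quotients are taken layer by layer in \cite{Cap}. Lemma \ref{propagation} is related to the growth lemmas of Landis \cite{La}. Localizing the range of the gradient by geometric arguments is an idea of \cite{DS,CF}, and cones of monotonicity come from free boundary theory \cite{Caf}. For intrinsic scaling and logarithmic estimates see \cite{DB}.

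\bigskip

Section \ref{S:prelim} fixes the notation and describes the lifting. In Section \ref{S:normalized} we introduce a compact family of normalized equations. Section \ref{S:propagation} contains the lemma on differences of solutions, which is applied to increments in Section \ref{S:increments}. Section \ref{S:lipschitz} gives an a priori Lipschitz estimate, and Section \ref{S:liouville} the Liouville theorem. In Section \ref{S:proof} we remove the a priori assumption by approximation and complete the proof.

\section{Preliminaries}\label{S:prelim}

We call $m,s,p_1,\ldots,p_n$ the \emph{data}, and $c\geq1$ denotes constants that depend only on them. For measurable functions, suprema and oscillations are essential ones.

\subsection{Weak solutions}

The identity of $\G$ is denoted by $0$, and $dx$ is the Haar measure, which is bi-invariant. The distance $d(x,y)$ is the infimum of the times needed to go from $x$ to $y$ along a curve with $\dot\gamma=\sum_kc_kX_k(\gamma)$ and $\sum_kc_k^2\leq1$. Setting $|g|=d(0,g)$, we have $d(x,xg)=|g|=|g^{-1}|$ and $|gh|\leq|g|+|h|$. We abbreviate $B_r=B(0,r)$ and $Q_r=Q_r(0,0)$. Note that $Q_\varrho(z')\subset Q_{r+\varrho}(z)$ if $z'\in Q_r(z)$.

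We split $\xi\in\R^m$ into blocks, $\xi=(\xi_1,\ldots,\xi_n)$, and put
\[
\|\xi\|=\max_i|\xi_i|,\qquad \ba_i(\xi_i)=|\xi_i|^{p_i-2}\xi_i,\qquad\ba=(\ba_1,\ldots,\ba_n).
\]
A function $u\in L^1_{loc}(Q)$ is a \emph{weak solution} of \eqref{maineq} if $\nabla_iu\in L^{p_i}_{loc}(Q)$ for every $i$ and $\p_tu=\dv_H\ba(\nH u)$ in the sense of distributions. Here $\dv_HF=\sum_kX_kF_k$.

We shall use the following standard identity, which is proved with Steklov averages. Suppose that $w$, $\nH w$ and $F$ are locally bounded, $w$ is continuous, and $\p_tw=\dv_HF$. If $G\in C^{1,1}$ and $\eta$ is a Lipschitz cut-off function with compact support in space, then
\begin{equation}\label{energy}
\begin{split}
\Big[\int G(w)\eta\,dx\Big]_{t_1}^{t_2}&+\int_{t_1}^{t_2}\!\!\int G''(w)\langle F,\nH w\rangle\eta\,dxdt\\
&=\int_{t_1}^{t_2}\!\!\int\big(G(w)\p_t\eta-G'(w)\langle F,\nH\eta\rangle\big)\,dxdt.
\end{split}
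\end{equation}

\subsection{Lifting to a free group}\label{SS:lifting}

Let $\F$ be the free nilpotent Lie group of step $s$ with generators $Y_1,\ldots,Y_m$. Let $\pi:\F\to\G$ be the surjective homomorphism that sends $Y_k$ to $X_k$. For $\varphi\in C_c^\infty(\F)$ define $\varphi^\flat(\pi(y))=\int_{\ker\pi}\varphi(hy)\,dh$. The map $\varphi\mapsto\varphi^\flat$ is onto $C_c^\infty(\G)$, and with a suitable normalization of the measures
\[
(Y_k\varphi)^\flat=X_k\varphi^\flat,\qquad\int_\F(f\circ\pi)\varphi\,dy=\int_\G f\varphi^\flat\,dx.
\]
Hence $Y_k(u\circ\pi)=(X_ku)\circ\pi$, and $u$ is a weak solution if and only if $u\circ\pi$ solves the same equation on $\F$. Curves lift with the same controls $c_k$, so $\pi(B(y,r))=B(\pi(y),r)$. Suprema and oscillations on corresponding cylinders therefore coincide.

Thus it suffices to work on $\F$, and \emph{from now on $\G$ is free}. We recall some of its properties; see \cite{BLU}. It is a Carnot group with layers $V_1,\ldots,V_s$, dilations $\delta_\lambda$ and homogeneous dimension $N$. The subgroups $\G_j=\exp(V_j\oplus\cdots\oplus V_s)$, with $\G_{s+1}=\{0\}$, satisfy $[\G_j,\G]\subset\G_{j+1}$. Since $|\exp(W_1+\cdots+W_s)|$ is comparable to $\sum_j|W_j|^{1/j}$ for $W_j\in V_j$,
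\begin{equation}\label{powers}
|g^k|\leq ck^{1/2}|g|\quad\text{for }g\in\G_2,\ k\geq1.
\end{equation}
The projection $x\mapsto\bar x$ onto $\G/\G_2=\R^m$ is a homomorphism, and $\nH(q\cdot\bar x)=q$ for $q\in\R^m$.

By freeness, for every $\ell\in(0,\infty)^n$ there is an automorphism $D_\ell$ that multiplies the fields of the $i$-th block by $\ell_i$. We have $D_{(\lambda,\ldots,\lambda)}=\delta_\lambda$. Moreover $D_\ell$ does not increase distances when all $\ell_i\leq1$, so that
\begin{equation}\label{nested}
D_\ell B_1\subset D_{\ell'}B_1\quad\text{if }\ell_i\leq\ell_i'\text{ for every }i.
\end{equation}

Finally, suppose that all $p_i=p\geq2$. Then $\langle\ba(\xi),\xi\rangle\geq c^{-1}|\xi|^p$ and $|\ba(\xi)|\leq c|\xi|^{p-1}$. Under these conditions, weak solutions in $L^p_{loc}$ are locally bounded. This is the classical estimate of \cite[Chapter V]{DB}, whose proof uses only the Caccioppoli and Sobolev inequalities; see \cite{ACCN} for the sub-Riemannian setting. So the last part of the Main Theorem follows from the first.

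\section{A normalized equation}\label{S:normalized}

Subtracting an affine function from a solution changes the equation. We now describe a compact family that contains all the equations obtained in this way, after rescaling.

For $b\in\R^m$ with $\|b\|\leq1$, let $\kappa_i=1-|b_i|$ and define $A^b=(A_1^b,\ldots,A_n^b)$ by
\[
A_i^b(\xi)=\int_0^1D\ba_i(b_i+\tau\kappa_i\xi_i)\,\xi_i\,d\tau.
\]
If $\kappa_i>0$, this equals $\kappa_i^{-1}\big(\ba_i(b_i+\kappa_i\xi_i)-\ba_i(b_i)\big)$. The map $(b,\xi)\mapsto A^b(\xi)$ is continuous, and $A^{-b}(\xi)=-A^b(-\xi)$.

\begin{lemma}\label{structure}
For every $b$ there is $\xi^*\in\R^m$ with the following property. If $\|\xi\|,\|\zeta\|\leq1$ and $\mu:=\langle A^b(\xi)-A^b(\zeta),\xi-\zeta\rangle$, then $|A^b(\xi)|\leq c$ and
\begin{equation}\label{struct}
|A^b(\xi)-A^b(\zeta)|^2+|\xi-\zeta|^P+\sum_{i=1}^n|\xi_i-\xi_i^*|^{p_i-2}|\xi_i-\zeta_i|^2\leq c\mu.
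\end{equation}
\end{lemma}

\begin{proof}
We have $A_i^b(\xi)-A_i^b(\zeta)=S_i(\xi_i-\zeta_i)$, where $S_i$ is the mean of $D\ba_i$ on the segment from $b_i+\kappa_i\zeta_i$ to $b_i+\kappa_i\xi_i$. This matrix is symmetric, and its eigenvalues are comparable to $\lambda_i^{p_i-2}$, where
\[
\lambda_i=|b_i+\kappa_i\xi_i|+|b_i+\kappa_i\zeta_i|\leq2.
\]
This gives the bound on $A^b$, since $A^b(0)=0$, and the bound on the first term of \eqref{struct}. If $\kappa_i\geq1/4$, we take $\xi_i^*=-b_i/\kappa_i$, so that $4\lambda_i\geq\max\{|\xi_i-\xi_i^*|,|\xi_i-\zeta_i|\}$. If $\kappa_i<1/4$, then $\lambda_i\geq1$ and we take $\xi_i^*=0$. The other two bounds follow.
\end{proof}

\begin{dfn}[Normalized solution]
Given a cylinder $\mathcal O$, we denote by $\Sc_b(\mathcal O)$ the set of weak solutions of
\[
\p_tu=\dv_HA^b(\nH u)\quad\text{in }\mathcal O
\]
such that $\|\nH u\|\leq1$ almost everywhere. We put $\Sc(\mathcal O)=\bigcup_b\Sc_b(\mathcal O)$.
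\end{dfn}

The classes $\Sc_b$ are invariant under addition of constants, left translations, time translations, and the rescalings $u\mapsto\lambda^{-1}u(\delta_\lambda x,\lambda^2t)$. Also, $-u\in\Sc_{-b}$ if $u\in\Sc_b$.

Normalized solutions are continuous, and for $u\in\Sc(Q_R)$
\begin{equation}\label{lip}
|u(z)-u(z')|\leq c\,\dpar(z,z')\quad\text{for }z,z'\in Q_{R/4}.
\end{equation}
In space this follows from the gradient bound. In time, let $\varphi\geq0$ be a bump function of integral one supported in $B(x,\varrho)$, where $\varrho=|t-t'|^{1/2}$. The equation gives $|\frac{d}{dt}\int u\varphi\,dx|\leq c/\varrho$, while $\int u\varphi\,dx$ differs from $u(x,t)$ by at most $c\varrho$.

Next we define intrinsic cylinders. Given $q\in\R^m$ and $\rho>0$, let $\omega_i=\omega_i(q,\rho)>0$ and $\ell_i=\ell_i(q,\rho)$ be determined by
\begin{equation}\label{omega}
\omega_i(|q_i|+\omega_i)^{\frac{p_i-2}{2}}=\rho,\qquad\ell_i=\frac{\rho}{\omega_i}=(|q_i|+\omega_i)^{\frac{p_i-2}{2}}.
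\end{equation}
Then
\begin{equation}\label{omegabounds}
\omega_i\leq\rho^{2/p_i},\qquad\ell_i\geq\rho^{1-2/p_i},\qquad\text{with equality if }q=0.
\end{equation}
For $z_0=(x_0,t_0)$ and $r>0$ we set
\[
\Cy(z_0;r,q,\rho)=x_0D_{r\ell}B_1\times(t_0-r^2,t_0].
\]

\begin{lemma}\label{rescaling}
Let $u$ be a weak solution of \eqref{maineq} in $\Cy(z_0;r,q,\rho)$, with $|\nabla_iu-q_i|\leq\omega_i$ there for every $i$. Then
\[
\tilde u(x,t)=\frac{u(x_0D_{r\ell}x,\,t_0+r^2t)-q\cdot\overline{D_{r\ell}x}}{\rho r}
\]
belongs to $\Sc(Q_1)$, and $\nabla_i\tilde u=(\nabla_iu-q_i)/\omega_i$ at corresponding points.
\end{lemma}

\begin{proof}
The formula for the gradient is the chain rule. A change of variables gives
\[
\p_t\tilde u=\sum_i\dv_i\frac{\ba_i(q_i+\omega_i\nabla_i\tilde u)-\ba_i(q_i)}{\rho\ell_i}.
\]
Let $b_i=q_i/(|q_i|+\omega_i)$, so that $\kappa_i=\omega_i/(|q_i|+\omega_i)$. By \eqref{omega} we have $\rho\ell_i=\kappa_i(|q_i|+\omega_i)^{p_i-1}$. Since $\ba_i$ is homogeneous of degree $p_i-1$, the quotient above equals $A_i^b(\nH\tilde u)$.
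\end{proof}

\section{A propagation lemma for the difference of two solutions}\label{S:propagation}

The next lemma is our substitute for a strong comparison principle. It is important that the error is a negative power of $R$.

\begin{lemma}\label{propagation}
There are $\gamma\in(0,1)$ and $R_0\geq1$, depending only on the data, with the following property. Let $R\geq R_0$, let $u_1,u_2\in\Sc_b(Q_R)$ for the same $b$, and put $w=u_2-u_1$. Then there is $(y,t)\in Q_{R/8}$ such that
\[
w(y',t)\geq w(0,0)-R^{-\gamma}\quad\text{for every }y'\in B(y,2).
\]
\end{lemma}

\begin{proof}
Let $\gamma=\frac1{2(P+N)}$ and $\sigma=R^{-\gamma}$. We may assume $w(0,0)=0$. Suppose that the conclusion fails. By \eqref{lip}, for every $(y,t)\in Q_{R/8}$ the ball $B(y,3)$ then contains a ball of radius $\sigma/c$ on which $w(\cdot,t)<-\sigma/2$.

Fix $j_0=4N+10$. For $0\leq j\leq j_0$ put
\[
k_j=-\frac\sigma2+\frac{j\sigma}{4j_0},\qquad r_j=\frac R8-\frac{jR}{16j_0},\qquad Y_j=|\{w>k_j\}\cap Q_{r_j}|.
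\]
For $j<j_0$ let $r_j'=(r_j+r_{j+1})/2$ and $\phi_j(\tau)=\min\{(\tau-k_j)_+,k_{j+1}-k_j\}$.

We apply \eqref{energy} with $F=A^b(\nH u_2)-A^b(\nH u_1)$ and $G(\tau)=\int_{k_j}^\tau\phi_j$. We take $\eta$ equal to $1$ on $Q_{r_j'}$, vanishing on the parabolic boundary of $Q_{r_j}$, and such that $|\nH\eta|^2+|\p_t\eta|\leq cR^{-2}$. Both $G(w)$ and $G'(w)$ vanish where $w\leq k_j$. Elsewhere $G(w)\leq cR$ by \eqref{lip}, and $G'(w)\leq1$. Hence Lemma \ref{structure} gives
\begin{equation}\label{cacc}
\iint_{Q_{r_j'}}|\nH\phi_j(w)|^P\,dxdt\leq cR^{-1}Y_j.
\end{equation}

On the other hand, for $(y,t)\in Q_{R/8}$ the function $\phi_j(w(\cdot,t))$ vanishes on a subset of $B(y,3)$ of measure at least $\sigma^N/c$. The Poincar\'e inequality on Carnot--Carath\'eodory balls \cite{Je}, with exponent $P$, therefore yields
\[
\int_{B(y,3)}\phi_j(w)^P\,dx\leq c\sigma^{-N}\int_{B(y,3)}|\nH\phi_j(w)|^P\,dx.
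\]
We integrate over $y\in B_{r_{j+1}+3}$ and $t\in(-r_{j+1}^2,0)$. If $R_0$ is large, then $r_{j+1}+6\leq r_j'$, and \eqref{cacc} gives
\[
(k_{j+1}-k_j)^PY_{j+1}\leq c\sigma^{-N}R^{-1}Y_j.
\]
Thus $Y_{j+1}\leq c\sigma^{-P-N}R^{-1}Y_j=cR^{-1/2}Y_j$, and after $j_0$ steps
\[
Y_{j_0}\leq cR^{N+2-j_0/2}=cR^{-N-3}.
\]
However, $w>-\sigma/4=k_{j_0}$ on $Q_{\sigma/c}$ by \eqref{lip}. Therefore $Y_{j_0}\geq\sigma^{N+2}/c\geq R^{-N-2}/c$, which is a contradiction if $R_0$ is large.
\end{proof}

\section{Estimates for the increments of normalized solutions}\label{S:increments}

For $g\in\G$ we write $\Delta_gu(x,t)=u(xg,t)-u(x,t)$. We say that property $(\mathrm V_j)$ holds if there are $\beta\in(0,1)$ and $c$, depending only on the data, such that
\begin{equation}\label{Vj}
|\Delta_gu(z)|\leq cr^{-\beta}|g|^{1+\beta}\quad\text{whenever }u\in\Sc(Q_r(z)),\ g\in\G_j,\ |g|<r/4.
\end{equation}
By invariance it is enough to check this for $z=(0,0)$ and $r=1$. Property $(\mathrm V_{s+1})$ is trivial.

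\begin{lemma}\label{doubling}
Let $1\leq j\leq s$ and assume $(\mathrm V_{j+1})$. There are $\theta,h_0\in(0,1)$, depending only on the data, with the following property. If $u\in\Sc(Q_1)$, $z\in Q_{1/2}$, $g\in\G_j$ and $0<h:=|g|\leq h_0$, then there is $z'\in Q_{\sqrt h}(z)$ such that
\begin{equation}\label{doub}
2\Delta_gu(z)\leq\Delta_{g^2}u(z')+ch^{1+\theta}.
\end{equation}
\end{lemma}

\begin{proof}
After a translation, $z=(0,0)$ and $u\in\Sc_b(Q_{1/2})$. Let $\beta$ be as in $(\mathrm V_{j+1})$ and let $R=h^{-\beta/4}$. Then $Rh\leq\sqrt h$, and $R\geq R_0$ if $h_0$ is small. The left translate $u(gx,t)$ belongs to $\Sc_b(Q_{Rh})$. Put
\[
w(x,t)=u(gx,t)-u(x,t),\qquad\text{so that}\quad w(0,0)=\Delta_gu(0,0).
\]
For $(x,t)\in Q_{2Rh}$ we have $gx=xgg'$, where $g'=g^{-1}x^{-1}gx\in\G_{j+1}$ and $|g'|\leq6Rh$. If $h_0$ is small, we may apply \eqref{Vj} in $Q_{1/4}(xg,t)\subset Q_{1/2}$ and obtain
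\begin{equation}\label{leftright}
|w(x,t)-\Delta_gu(x,t)|=|\Delta_{g'}u(xg,t)|\leq c(Rh)^{1+\beta}\leq ch^{1+\beta/2}.
\end{equation}
By Lemma \ref{propagation}, rescaled by the factor $h$, there is $z'=(y,t)\in Q_{Rh}$ such that $w(\cdot,t)\geq w(0,0)-hR^{-\gamma}$ on $B(y,2h)$. This ball contains both $y$ and $yg$. By \eqref{leftright}, with $\theta=\beta\gamma/4$,
\[
\Delta_{g^2}u(y,t)=\Delta_gu(y,t)+\Delta_gu(yg,t)\geq2\Delta_gu(0,0)-ch^{1+\theta}.\qedhere
\]
\end{proof}

\begin{prop}\label{vertical}
Property $(\mathrm V_2)$ holds.
\end{prop}

\begin{proof}
We show that $(\mathrm V_{j+1})$ implies $(\mathrm V_j)$ for $2\leq j\leq s$. Let $u\in\Sc(Q_1)$, $g\in\G_j$ and $0<h=|g|<1/4$. Let $h_*>0$ be a small constant depending on the data. If $h>h_*$, then \eqref{Vj} follows from \eqref{lip}. Otherwise let $K\geq0$ be the largest integer with $2^{K/2}h\leq h_*$.

Put $g_k=g^{2^k}$. By \eqref{powers}, $|g_k|\leq c2^{k/2}h$. For $h_*$ small, it follows that $|g_k|\leq h_0$ for $k\leq K$ and that $\sum_{k\leq K}|g_k|^{1/2}<1/8$. So we can apply Lemma \ref{doubling} successively to $g_0,\ldots,g_{K-1}$, starting from the origin, and we reach a point $z_K\in Q_{1/8}$ with
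\[
\Delta_gu(0,0)\leq2^{-K}\Delta_{g_K}u(z_K)+c\sum_{k<K}2^{-k}(2^{k/2}h)^{1+\theta}.
\]
The first term on the right is at most $c2^{-K}\leq ch^2$, by \eqref{lip}. The sum is at most $ch^{1+\theta}$, because $\theta<1$. Applying the same argument to $-u$ gives $(\mathrm V_j)$ with $\beta=\theta$.
\end{proof}

Lemma \ref{doubling} is now available for $j=1$, and we use it to estimate the horizontal gradient.

\begin{prop}\label{flat}
For every $\e>0$ there is $\delta>0$, depending only on $\e$ and the data, with the following property. If $u\in\Sc(Q_1)$, $q\in\R^m$ and
\[
\osc_{x\in B_1}\big(u(x,t)-q\cdot\bar x\big)\leq\delta\quad\text{for every }t\in(-1,0],
\]
then $|\nH u-q|\leq\e$ almost everywhere in $Q_{1/4}$.
\end{prop}

\begin{proof}
Fix a unit vector $e\in\R^m$. Let $g_h=\exp(h\sum_ke_kX_k)$ and $D_hu=h^{-1}\Delta_{g_h}u$. Since $|g_h|=h$ and $g_h^2=g_{2h}$, inequality \eqref{doub} reads
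\[
D_hu(z)\leq D_{2h}u(z')+ch^\theta,\qquad z'\in Q_{\sqrt h}(z).
\]
Let $H\leq h_0$ be so small that $\sum_{k\geq0}(2^{-k}H)^{1/2}<1/4$. We start from any $z\in Q_{1/4}$ and $h=2^{-K}H$, and iterate $K$ times. All the points remain in $Q_{1/2}$, so
\[
D_{2^{-K}H}u(z)\leq\sup_{Q_{1/2}}D_Hu+cH^\theta\leq e\cdot q+\frac\delta H+cH^\theta.
\]
As $K\to\infty$, the left-hand side converges to $e\cdot\nH u$ in the sense of distributions. Since $e$ is arbitrary, $|\nH u-q|\leq\delta/H+cH^\theta$ almost everywhere in $Q_{1/4}$. We choose first $H$ and then $\delta$.
\end{proof}

\section{A uniform Lipschitz estimate}\label{S:lipschitz}

Here we prove \eqref{mainlip} assuming that the gradient is bounded. This assumption is removed in Section \ref{S:proof}.

\begin{thrm}\label{apriori}
Let $u$ be a bounded weak solution of \eqref{maineq} in $Q_{4r}(z_0)$, and assume that $\nH u\in L^\infty(Q_{4r}(z_0))$. Then \eqref{mainlip} holds.
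\end{thrm}

\begin{proof}
Equation \eqref{maineq} is invariant under translations and under $u\mapsto r^{-1}u(\delta_rx,r^2t)$, so we may take $z_0=(0,0)$ and $r=1$. Define
\[
E(\tau)=\max_i\sup_{Q_\tau}|\nabla_iu|^{p_i/2}.
\]
Fix $2\leq\tau<\tau'\leq4$, and put $\rho=\max\{1,E(\tau')\}$ and $\varrho=(\tau'-\tau)\rho^{2/P-1}$. By \eqref{nested} and \eqref{omegabounds}, for every $z\in Q_\tau$ the cylinder $\Cy(z;\varrho,0,\rho)$ is contained in $Q_{\tau'}$, and $|\nabla_iu|\leq\omega_i(0,\rho)$ there. Lemma \ref{rescaling} produces $\tilde u\in\Sc(Q_1)$ with
\[
\osc_{Q_1}\tilde u\leq\frac{M}{\rho\varrho}=\frac{M}{\rho^{2/P}(\tau'-\tau)}.
\]
Let $\delta$ correspond to $\e=1/2$ in Proposition \ref{flat}. If the right-hand side is at most $\delta$, then $|\nH\tilde u|\leq1/2$ in $Q_{1/4}$. As $z$ is arbitrary, this gives $E(\tau)\leq\rho/2$. Otherwise $E(\tau)\leq\rho\leq cM^{P/2}(\tau'-\tau)^{-P/2}$. In both cases
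\[
E(\tau)\leq\tfrac12E(\tau')+\tfrac12+cM^{P/2}(\tau'-\tau)^{-P/2}.
\]
Since $E$ is bounded, the standard iteration lemma \cite[Lemma 6.1]{Giu} gives $E(2)\leq cM^{P/2}$.
\end{proof}

\section{A Liouville theorem for normalized solutions}\label{S:liouville}

\begin{thrm}\label{liouville}
If $u\in\Sc(\G\times(-\infty,0])$, then $u(x,t)=u(0,0)+q\cdot\bar x$ for some $q\in\R^m$ with $\|q\|\leq1$.
\end{thrm}

Let $u\in\Sc_b(\G\times(-\infty,0])$. Letting $r\to\infty$ in Proposition \ref{vertical}, we see that $u(xg,t)=u(x,t)$ for every $g\in\G_2$. So $u$ depends only on $(\bar x,t)$ and, as in Subsection \ref{SS:lifting}, it solves the same equation on $\R^m$. \emph{Until the theorem is proved we take $\G=\R^m$}, and we write $\nabla$ for $\nH$ and $A$ for $A^b$. It is enough to show that $\nabla u$ is constant, since the equation then gives $\p_tu=0$.

\subsection{The choice of a direction}

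Let $\mathcal R\subset\{\|\xi\|\leq1\}$ be the essential range of $\nabla u$, which is compact. With $\xi^*$ as in Lemma \ref{structure}, let $q$ be a maximum point on $\mathcal R$ of
\[
\Phi(\xi)=\sum_{i=1}^n\big(|\xi_i-\xi_i^*|+|\xi_i-\xi_i^*|^2\big).
\]
If $q=\xi^*$, then $\mathcal R=\{q\}$ and we are done. Otherwise let $I=\{i:q_i\neq\xi_i^*\}$ and let $J$ be the set of the remaining indices, which may be empty. We write $\xi=\xi_I+\xi_J$ and $\nabla=\nabla_I+\nabla_J$ for the corresponding orthogonal splittings. Define $e\in\R^m\setminus\{0\}$ and $\sigma_0>0$ by
\[
e_i=\frac{q_i-\xi_i^*}{|q_i-\xi_i^*|}+2(q_i-\xi_i^*)\ \ (i\in I),\qquad e_J=0,\qquad\sigma_0=\tfrac14\min_{i\in I}|q_i-\xi_i^*|^2.
\]
By the convexity of the norm, for every $\xi$,
\[
\Phi(\xi)\geq\Phi(q)+e\cdot(\xi-q)+|\xi_J-q_J|+|\xi-q|^2.
\]
Put $U=q\cdot x-u$ and $v=e\cdot\nabla U$. Since $\Phi(\nabla u)\leq\Phi(q)$ and $q\in\mathcal R$,
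\begin{equation}\label{corner}
v\geq|\nabla_JU|+|\nabla U|^2\quad\text{a.e.},\qquad\inf v=0.
\end{equation}
In particular, where $v\leq\sigma_0$ we have $|\nabla_iu-\xi_i^*|\geq\sqrt{\sigma_0}$ for all $i\in I$. By \eqref{struct}, at almost every such point
\begin{equation}\label{Ielliptic}
|(\nabla u-\zeta)_I|^2\leq C\langle A(\nabla u)-A(\zeta),\nabla u-\zeta\rangle\quad\text{for all }\|\zeta\|\leq1.
\end{equation}
In this section $C$ may depend on $e$ and $\sigma_0$ as well as on the data. The rescalings $u\mapsto R^{-1}u(Rx,R^2t)$ do not change $\mathcal R$, so we use the same $q$, $e$, $\sigma_0$ and $C$ for all of them.

\subsection{Caccioppoli and Poincar\'e-type inequalities}

We use two families of functions of $\tau\geq0$:
\begin{itemize}
\item[(a)] $\Theta=\Psi=(k-\tau)_+$ and $G=\frac12\Theta^2$, where $0<k\leq\sigma_0/2$;
\item[(b)] $\Theta=\log_+\frac{\sigma}{\tau+\e}$, $\Psi=1$ and $G=\Theta-\big(1-\frac{\tau+\e}\sigma\big)_+$, where $0<\e<\sigma\leq\sigma_0/2$.
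\end{itemize}
In both cases $\Theta$ is Lipschitz, nonincreasing, and zero for $\tau\geq\sigma_0/2$. Moreover $0\leq G\in C^{1,1}$, $G''=(\Theta')^2$ and $|G'|\leq\Psi|\Theta'|$. The number $S=\sup_\tau\tau|\Theta'(\tau)|$ is at most $k$ in case (a) and at most $1$ in case (b). In the next two lemmas, $C$ does not depend on $k,\sigma,\e$.

\begin{lemma}\label{caccv}
We have $\nabla_I\Theta(v)\in L^2_{loc}$. For $t_1<t_2\leq0$ and every Lipschitz function $\eta$ with compact support in space,
\begin{multline*}
\Big[\int G(v)\eta^2\,dx\Big]_{t_1}^{t_2}+\frac1C\int_{t_1}^{t_2}\!\!\int|\nabla_I\Theta(v)|^2\eta^2\,dxdt\\
\leq C\int_{t_1}^{t_2}\!\!\int\big(G(v)|\eta\p_t\eta|+\Psi(v)^2|\nabla\eta|^2\big)\,dxdt.
\end{multline*}
\end{lemma}

\begin{proof}
For $0<h\leq1$ let
\[
w_h(x,t)=\frac{U(x+he,t)-U(x,t)}h=\frac1h\int_0^hv(x+\tau e,t)\,d\tau.
\]
These functions are nonnegative and uniformly bounded, and for every $t$ they converge to $v(\cdot,t)$ almost everywhere as $h\to0$. They satisfy $\p_tw_h=\dv F_h$, where
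\[
F_h(x,t)=h^{-1}\big(A(\nabla u(x,t))-A(\nabla u(x+he,t))\big).
\]
By \eqref{struct}, $\mu_h:=\langle F_h,\nabla w_h\rangle\geq|F_h|^2/c$. Identity \eqref{energy}, with $\eta^2$ in place of $\eta$, and Young's inequality give
\begin{multline}\label{cacch}
\Big[\int G(w_h)\eta^2\,dx\Big]_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}\!\!\int\Theta'(w_h)^2\mu_h\eta^2\,dxdt\\
\leq c\int_{t_1}^{t_2}\!\!\int\big(G(w_h)|\eta\p_t\eta|+\Psi(w_h)^2|\nabla\eta|^2\big)\,dxdt.
\end{multline}
The same computation with $G(\tau)=\tau^2/2$ shows that $\mu_h$ is bounded in $L^1_{loc}$, uniformly in $h$.

By \eqref{Ielliptic}, $|\nabla_Iw_h|^2\leq C\mu_h$ at the points where $v\leq\sigma_0$. So this inequality holds wherever $\Theta'(w_h)\neq0$, except possibly on
\[
E_h=\{w_h\leq\sigma_0/2,\ v>\sigma_0\}.
\]
We show that $E_h$ is negligible. Let $v_0=\min\{v,\sigma_0\}$. If $v_0(x+he,t)\neq v_0(x,t)$, then \eqref{Ielliptic} applies at one of the two points. Since $e_J=0$, we get
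\[
|v_0(x+he,t)-v_0(x,t)|^2\leq Ch^2\mu_h(x,t).
\]
Hence $\|v_0(\cdot+he,\cdot)-v_0\|_{L^2(K)}=O(h)$ on every bounded set $K$. On $E_h$,
\[
v_0(x,t)-\frac1h\int_0^hv_0(x+\tau e,t)\,d\tau\geq\sigma_0-w_h(x,t)\geq\frac{\sigma_0}2,
\]
so $|E_h\cap K|=O(h^2)$ by Chebyshev's inequality. As $|\nabla w_h|\leq c/h$, it follows that $\mathbf 1_{E_h}\nabla_I\Theta(w_h)\to0$ in $L^1_{loc}$.

The remaining part $g_h=(1-\mathbf 1_{E_h})\nabla_I\Theta(w_h)$ satisfies $|g_h|^2\leq C\Theta'(w_h)^2\mu_h$. Thus it is bounded in $L^2_{loc}$ and converges weakly to $\nabla_I\Theta(v)$. The lemma follows from \eqref{cacch} by lower semicontinuity and dominated convergence.
\end{proof}

Lemma \ref{caccv} gives no information in the directions of $J$. This is supplied by \eqref{corner}.

\begin{lemma}\label{poincarev}
Let $C_0=1+2|e|$. For almost every $t$, and for all $r,\varrho>0$, $0<\lambda\leq1$ and $|y|\leq\varrho$,
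\begin{multline*}
\int_{B_r}\big(\Theta(v(x,t))-\Theta(v(x+y,t))-\lambda S\big)_+^2\,dx\\
\leq C\Big(\frac\varrho\lambda\Big)^2\int_{B_{r+C_0\varrho/\lambda}}|\nabla_I\Theta(v(x,t))|^2\,dx.
\end{multline*}
\end{lemma}

\begin{proof}
We omit $t$, and put $f=\Theta(v)$ and $l=\varrho/\lambda$. By \eqref{corner}, $U$ is nondecreasing in the directions $\varrho e\pm y_J$. Therefore
\[
U(x+y_J+le)-U(x+y_J-le)\leq U(x+(l+\varrho)e)-U(x-(l+\varrho)e).
\]
For almost every $x$, this says that
\[
\int_{-l}^lv(x+y_J+\tau e)\,d\tau\leq\int_{-l-\varrho}^{l+\varrho}v(x+\tau e)\,d\tau.
\]
Let $\Gamma(x)=\{x+\tau e:|\tau|\leq2l\}$, and let $v^*$ be the supremum of $v$ on $\Gamma(x)$. By the last inequality, the infimum of $v$ on $\Gamma(x+y_J)$ is at most $(1+\lambda)v^*$. Since $\Theta$ is nonincreasing,
\[
\sup_{\Gamma(x+y_J)}f\geq\Theta((1+\lambda)v^*)\geq\Theta(v^*)-\lambda S=\inf_{\Gamma(x)}f-\lambda S.
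\]
As $e_J=0$, the function $f$ is absolutely continuous on almost every line parallel to $e$. Its oscillation on $\Gamma(x)$ is at most $O(x):=|e|\int_{-2l}^{2l}|\nabla_If(x+\tau e)|\,d\tau$. Hence, for almost every $x$,
\[
f(x)-f(x+y)-\lambda S\leq O(x)+O(x+y_J)+\varrho\int_0^1|\nabla_If(x+y_J+\tau y_I)|\,d\tau.
\]
We conclude by taking the $L^2(B_r)$ norm of the positive part.
\end{proof}

\subsection{Lower bounds for the directional derivative}

With these two inequalities we can carry out De Giorgi's argument.

\begin{lemma}\label{critical}
There is $\nu>0$, depending only on $e$, $\sigma_0$ and the data, such that for $0<k\leq\sigma_0/2$ and $R>0$,
\[
|\{v<k\}\cap Q_{2R}|\leq\nu R^{m+2}\quad\Longrightarrow\quad v\geq k/2\ \text{ a.e. in }Q_R.
\]
\end{lemma}

\begin{proof}
By scaling we take $R=1$. For $j\geq0$ let
\[
k_j=\tfrac k2(1+2^{-j}),\quad d_j=k_j-k_{j+1}=2^{-j-2}k,\quad r_j=1+2^{-j},\quad r_j'=r_{j+1}+2^{-j-2}.
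\]
Put $f_j=(k_j-v)_+$ and $Y_j=|\{v<k_j\}\cap Q_{r_j}|$. We may assume that all $Y_j$ are positive. Since $f_j\leq k$, Lemma \ref{caccv} in case (a) gives
\begin{equation}\label{dg}
\sup_{-r_j'^2<t\leq0}\int_{B_{r_j'}}f_j^2\,dx+\iint_{Q_{r_j'}}|\nabla_If_j|^2\,dxdt\leq C4^jk^2Y_j.
\end{equation}
In particular, at each of these times, $|\{f_j>d_j/4\}\cap B_{r_j'}|\leq C_116^jY_j$. Define $\varrho$ by $|B_\varrho|=2C_116^jY_j$, and let $\lambda=2^{-j-4}$, so that $\lambda S\leq d_j/4$.

Suppose first that $C_0\varrho/\lambda\leq2^{-j-2}$. If $(x,t)\in Q_{r_{j+1}}$ and $v(x,t)<k_{j+1}$, then $f_j(x,t)>d_j$, while $f_j(x+y,t)\leq d_j/4$ for at least half of the points $y\in B_\varrho$. We average Lemma \ref{poincarev} over $y\in B_\varrho$, integrate in time and use \eqref{dg}. This gives
\[
\tfrac18d_j^2Y_{j+1}\leq C(\varrho/\lambda)^24^jk^2Y_j,
\]
and therefore
\begin{equation}\label{rec}
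Y_{j+1}\leq C^{j+1}Y_j^{1+2/m}.
\end{equation}
If instead $C_0\varrho/\lambda>2^{-j-2}$, then $C^{j+1}Y_j^{2/m}\geq1$, and \eqref{rec} follows from $Y_{j+1}\leq Y_j$.

The constant in \eqref{rec} does not depend on $k$. So $Y_j\to0$ if $Y_0\leq\nu$ and $\nu$ is small enough \cite[Chapter I, Lemma 4.1]{DB}.
\end{proof}

\begin{lemma}\label{expansion}
Given $0<\sigma\leq\sigma_0/2$ and $0<\delta<|B_1|$, there are $a,k>0$ such that, for every $R>0$,
\[
|\{v\geq\sigma\}\cap Q_R|\geq\delta R^{m+2}\quad\Longrightarrow\quad v\geq k/2\ \text{ a.e. in }Q_{aR}.
\]
\end{lemma}

\begin{proof}
Again we take $R=1$. Define $a$ by $4a^2|B_1|=\delta/2$. There is $t_1\in(-1,-4a^2)$ such that $|\{v(\cdot,t_1)\geq\sigma\}\cap B_1|\geq\delta/2$. We use case (b) with $\e=\sigma\exp(-\Lambda)$, where $\Lambda\geq1$ is large. Then $0\leq\Theta\leq\Lambda$ and $\Theta-1\leq G\leq\Theta$. By Lemma \ref{caccv},
\begin{equation}\label{loggrad}
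\int_{-1}^0\int_{B_{1+3C_0}}|\nabla_I\Theta(v)|^2\,dxdt\leq C\Lambda.
\end{equation}

Let $\eta=\eta(x)$ satisfy $0\leq\eta\leq1$, with $\eta=1$ on $B_1$ and $\supp\eta\subset B_2$. Since $G(v)=0$ where $v\geq\sigma$, Lemma \ref{caccv} also gives, for $t_1<t\leq0$,
\[
\int\Theta(v(x,t))\eta^2\,dx\leq\Lambda\Big(\int\eta^2\,dx-\frac\delta2\Big)+C.
\]
For large $\Lambda$ this implies $\int(\Lambda-\Theta(v))\eta^2\,dx\geq\Lambda\delta/4$. Hence, with $\delta'=\delta/(8|B_2|)$, the set
\[
E_t=\{x\in B_2:\Theta(v(x,t))\leq(1-\delta')\Lambda\}
\]
has measure at least $\delta/8$.

Define $k\in(0,\sigma)$ by $\Theta(k)=(1-\delta'/2)\Lambda$. If $v(x,t)<k$ and $x+y\in E_t$, then for large $\Lambda$
\[
\Theta(v(x,t))-\Theta(v(x+y,t))-S\geq\delta'\Lambda/4.
\]
We apply Lemma \ref{poincarev} with $r=\lambda=1$ and $\varrho=3$, and integrate over $y\in B_3$ and $t\in(t_1,0)$. By \eqref{loggrad},
\[
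\frac\delta8\Big(\frac{\delta'\Lambda}4\Big)^2|\{v<k\}\cap Q_{2a}|\leq C\Lambda.
\]
We choose $\Lambda$ so large that $|\{v<k\}\cap Q_{2a}|\leq\nu a^{m+2}$, and apply Lemma \ref{critical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Fix $\sigma$ and $\delta$ as in Lemma \ref{expansion}. Since $\inf v=0$, the conclusion of that lemma fails for all large $R$, and so does its hypothesis. As $\sigma$ and $\delta$ are arbitrary, $v(Rx,R^2t)\to0$ in measure on $Q_1$ as $R\to\infty$.

Let $u_R(x,t)=R^{-1}(u(Rx,R^2t)-u(0,0))$. By \eqref{corner}, $\nabla u_R\to q$ in $L^2(Q_1)$. By \eqref{lip}, the functions $u_R$ are uniformly bounded and equicontinuous on $Q_1$. Every uniform limit has spatial gradient $q$, so
\[
\sup_{-1<t\leq0}\ \osc_{x\in B_1}\big(u_R(x,t)-q\cdot x\big)\to0.
\]
Proposition \ref{flat} now gives $\sup_{Q_{R/4}}|\nabla u-q|\to0$. Hence $\nabla u\equiv q$.
\end{proof}

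We return to the free group $\G$, and deduce a decay estimate which is uniform in $b$.

\begin{cor}\label{decay}
For every $\e>0$ there is $\vartheta\in(0,1)$, depending only on $\e$ and the data, with the following property. For every $u\in\Sc(Q_1)$ there is $q$, with $\|q\|\leq1$, such that $|\nH u-q|\leq\e$ almost everywhere in $Q_\vartheta$.
\end{cor}

\begin{proof}
Suppose that the statement fails for $\vartheta=1/k$, for every $k\geq2$. After rescaling we obtain $u_k\in\Sc_{b^k}(Q_k)$ with $u_k(0,0)=0$ and
\begin{equation}\label{fail}
\sup_{Q_1}|\nH u_k-q|>\e\quad\text{for all }\|q\|\leq1.
\end{equation}
By \eqref{lip}, along a subsequence $b^k\to b$ and $u_k\to u$ uniformly on bounded subsets of $\G\times(-\infty,0]$.

We apply \eqref{energy} to $w=u_k-u_l$, with $G(w)=w^2/2$. For every cut-off function $\eta\geq0$ with bounded support we find
\[
\iint\langle A^{b^k}(\nH u_k)-A^{b^l}(\nH u_l),\nH u_k-\nH u_l\rangle\eta\,dxdt\to0\quad\text{as }k,l\to\infty.
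\]
Since $A^{b^k}\to A^b$ uniformly on $\{\|\xi\|\leq1\}$, \eqref{struct} shows that $\nH u_k$ is a Cauchy sequence in $L^P_{loc}$. Thus $u\in\Sc_b(\G\times(-\infty,0])$, and $u=q\cdot\bar x$ by Theorem \ref{liouville}. Proposition \ref{flat}, rescaled to $Q_4$, contradicts \eqref{fail} for large $k$.
\end{proof}

\section{Local H\"older regularity for the gradient of solutions}\label{S:proof}

\subsection{Proof of the Main Theorem}

Let $u$ be a locally bounded weak solution of \eqref{maineq}. We first approximate $u$ by solutions of the same equation with locally bounded gradient, in order to apply Theorem \ref{apriori}. Then we iterate Corollary \ref{decay}.

\subsubsection*{Step 1: A penalized problem on the whole group.}
Fix open sets $Q'\Subset Q''\Subset Q$. Let $\zeta\in C_c^\infty(Q)$, with $0\leq\zeta\leq1$ and $\zeta=1$ on $Q''$, and put $\Sigma=\supp\zeta\setminus Q''$. Let $\chi\in C_c^\infty(\G\times\R)$ satisfy $0\leq\chi\leq1$, with $\chi=0$ on $Q'$ and $\chi=1$ in a neighborhood of $\Sigma$. The function $\hat u=\zeta u$, extended by zero, satisfies
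\begin{equation}\label{uhat}
\p_t\hat u=\dv_H\big(\ba(\nH\hat u)+F\big)+f\quad\text{in }\G\times(0,T),
\end{equation}
where
\[
F=\zeta\ba(\nH u)-\ba(\nH\hat u),\qquad f=u\p_t\zeta-\langle\ba(\nH u),\nH\zeta\rangle.
\]
Here $F_i\in L^{p_i'}$ and $f\in L^1$, and both vanish outside $\Sigma$.

Let $M_0=\sup|\hat u|$. Choose $\varphi_k\in C_c^\infty(\G\times(0,T))$ with $|\varphi_k|\leq M_0$ and $\|\varphi_k-\hat u\|_{L^2}\leq1/k$, and consider
\begin{equation}\label{penalized}
\p_tu_k=\dv_H\ba(\nH u_k)+k\chi(\varphi_k-u_k)\quad\text{in }\G\times(0,T),\qquad u_k(\cdot,0)=0.
\end{equation}
The functional $\mathcal E(\psi)=\sum_ip_i^{-1}\int_\G|\nabla_i\psi|^{p_i}dx$ is convex and lower semicontinuous on $L^2(\G)$. By \cite[Theorem 3.6]{Br}, its gradient flow with zero initial datum and a source in $L^2(0,T;L^2(\G))$ has a unique solution in $W^{1,2}(0,T;L^2(\G))$, along which $\mathcal E$ is bounded. The solution depends in a Lipschitz way on the source, from $L^1(0,T;L^2)$ to $C([0,T];L^2)$. A contraction argument therefore gives a solution $u_k$ of \eqref{penalized} in the same class. For almost every $t$, the equation may be tested with any $\psi\in L^2(\G)$ such that $\mathcal E(\psi)<\infty$.

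Since $\chi=0$ on $Q'$, the function $u_k$ solves \eqref{maineq} in $Q'$.

\subsubsection*{Step 2: Bounds for the approximating solutions.}
Testing \eqref{penalized} with $(\pm u_k-M_0)_+$ gives $|u_k|\leq M_0$.

Next, let $W$ be an element of the Lie algebra, let $g=\exp W$, and put $w(x,t)=u_k(gx,t)-u_k(x,t)$. The right-invariant derivatives of $\chi$ and $\varphi_k$ are bounded. Hence
\[
\p_tw=\dv_H\big(\ba(\nH u_k+\nH w)-\ba(\nH u_k)\big)-k\chi w+\psi,\qquad|\psi|\leq C_k|W|,
\]
where $|W|$ is a Euclidean norm. Testing with $(\pm w-C_k|W|t)_+$ and using the monotonicity of $\ba$, we get $|w|\leq C_k|W|T$. So all the first-order right-invariant derivatives of $u_k$ are bounded. They span the tangent space at every point, and thus $\nH u_k$ is locally bounded.

Theorem \ref{apriori} now shows that $\nH u_k$ is locally bounded in $Q'$, \emph{uniformly in $k$}.

\subsubsection*{Step 3: Convergence of the approximating solutions.}
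Let $w_k=u_k-\hat u$, so that $|w_k|\leq2M_0$. We subtract \eqref{uhat} from \eqref{penalized} and test with $w_k$. To justify this, we first replace $\hat u$ by an average $\int\phi(g)\hat u(gx,t)\,dg$, where $\phi$ is a mollifier. This operation commutes with the fields $X_1,\ldots,X_m$, and produces a compactly supported function in $W^{1,1}(0,T;L^2(\G))$. We discard the nonnegative term at time $T$ and let $\phi$ concentrate at the identity. The result is
\begin{multline*}
\iint\langle\ba(\nH u_k)-\ba(\nH\hat u),\nH w_k\rangle+k\iint\chi w_k^2\\
\leq k\iint\chi(\varphi_k-\hat u)w_k+\iint\big(\langle F,\nH w_k\rangle-fw_k\big).
\end{multline*}
Since $\langle\ba_i(\xi_i)-\ba_i(\xi_i'),\xi_i-\xi_i'\rangle\geq2^{2-p_i}|\xi_i-\xi_i'|^{p_i}$, Young's inequality gives
\begin{equation}\label{conv}
\frac1c\sum_i\iint|\nabla_iw_k|^{p_i}+\frac k2\iint\chi w_k^2\leq\frac1{2k}+\iint_\Sigma\big(\langle F,\nH w_k\rangle-fw_k\big).
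\end{equation}
By another application of Young's inequality, the left-hand side is bounded in $k$. Hence $w_k\to0$ in $L^2$ in a neighborhood of $\Sigma$, and $\nabla_iw_k\rightharpoonup0$ weakly in $L^{p_i}$ there. As $w_k$ is uniformly bounded, the right-hand side of \eqref{conv} tends to zero. Therefore $\nabla_iu_k\to\nabla_iu$ in $L^{p_i}(Q')$.

\subsubsection*{Step 4: Local Lipschitz estimate for $u$.}
By Steps 2 and 3, $\nH u$ is locally bounded in $Q'$. Since $Q'$ is arbitrary, it is locally bounded in $Q$. Theorem \ref{apriori} then applies to $u$ itself and proves \eqref{mainlip}.

\subsubsection*{Step 5: Iteration in intrinsic cylinders.}
By translation and scaling we take $z_0=(0,0)$ and $r=1$. Let
\[
\rho_0=\max\Big\{1,\ \max_i\sup_{Q_2}|\nabla_iu|^{p_i/2}\Big\}\leq cM^{P/2}.
\]
Let $\e=2^{-P/2}$, let $\vartheta$ be given by Corollary \ref{decay}, and put
\[
\lambda=2\e\vartheta\leq\vartheta,\qquad\rho_k=2^{-k}\rho_0,\qquad r_k=\lambda^k/\rho_0.
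\]
Fix $z\in Q_1$. We claim that there are vectors $q^k\in\R^m$ such that $\Cy_k:=\Cy(z;r_k,q^k,\rho_k)\subset Q_2$ and
\begin{equation}\label{claim}
|\nabla_iu-q_i^k|\leq\omega_i(q^k,\rho_k)\quad\text{a.e. in }\Cy_k,\text{ for every }i.
\end{equation}
For $k=0$ we take $q^0=0$. By \eqref{omegabounds} we have $\ell_i(0,\rho_0)\leq\rho_0$, so $\Cy_0\subset Q_1(z)\subset Q_2$, and \eqref{claim} follows from the definition of $\rho_0$.

Assume the claim for some $k$, and write $\omega_i,\ell_i$ for the corresponding numbers. We apply Lemma \ref{rescaling} and then Corollary \ref{decay}. Returning to the original variables, we find $q^{k+1}$ such that $|q_i^{k+1}-q_i^k|\leq\omega_i$ and
\[
|\nabla_iu-q_i^{k+1}|\leq\e\omega_i\quad\text{a.e. in }\Cy(z;\vartheta r_k,q^k,\rho_k).
\]
Write $\omega_i',\ell_i'$ for the numbers associated with $(q^{k+1},\rho_{k+1})$. We have
\[
\e\omega_i\big(|q_i^{k+1}|+\e\omega_i\big)^{\frac{p_i-2}2}\leq\e2^{\frac{P-2}2}\,\omega_i\big(|q_i^k|+\omega_i\big)^{\frac{p_i-2}2}=\rho_{k+1}.
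\]
The left-hand side of the first equation in \eqref{omega} is increasing in $\omega_i$, so $\omega_i'\geq\e\omega_i$. Consequently $\ell_i'\leq\ell_i/(2\e)$. Thus $r_{k+1}\ell_i'\leq\vartheta r_k\ell_i$ and $r_{k+1}\leq\vartheta r_k$. By \eqref{nested}, $\Cy_{k+1}\subset\Cy(z;\vartheta r_k,q^k,\rho_k)$, and the claim holds for $k+1$.

\subsubsection*{Step 6: Local H\"older estimate for $\nH u$.}
By \eqref{omegabounds} and $\rho_0\geq1$,
\[
\omega_i(q^k,\rho_k)\leq2^{-2k/P}\rho_0,\qquad\ell_i(q^k,\rho_k)\geq2^{-k}.
\]
So $\Cy_k$ contains the cylinder $Q_\tau(z)$ with $\tau=(\lambda/2)^k/\rho_0$, and the oscillation of $\nH u$ on it is at most $c2^{-2k/P}\rho_0$. Define $\alpha\in(0,1)$ by $(\lambda/2)^\alpha=2^{-2/P}$. It depends only on the data, and we obtain
\begin{equation}\label{final}
\osc_{Q_\tau(z)}\nH u\leq c\rho_0(\rho_0\tau)^\alpha\leq cM^P\tau^\alpha\quad\text{for }z\in Q_1,\ 0<\tau\leq1.
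\end{equation}
For $\tau>1/\rho_0$ we used only the bound $\|\nH u\|\leq\rho_0$ in $Q_2$.

By Subsection \ref{SS:lifting}, estimates \eqref{mainlip} and \eqref{final} pass from the free group to the original one. By \eqref{final}, $\nH u$ has a continuous representative. Let $z,z'\in Q_1$, with $z'$ not later than $z$, and let $\tau=2\dpar(z,z')>0$. If $\tau\leq1$, then $z'\in Q_\tau(z)$ and \eqref{mainhol} follows from \eqref{final}. If $\tau>1$, it follows from \eqref{mainlip}. \qed

\end{document}
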